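\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Branched maximal sections over the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\maketitle

\begin{abstract}
We construct branched maximal sections over $S^3$ which avoid excess $(-2)$-classes. In Donaldson's programme these are the adiabatic limits of compact $G_2$ manifolds with collapsing K3 fibres. Every matching pair of Lefschetz K3 fibrations gives an open family of solutions.
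\end{abstract}

\section{Introduction}

Let $\Lambda$ be the K3 lattice, and let $\langle,\rangle$ be the form of signature $(3,19)$ on $\Lambda\otimes\R=\R^{3,19}$. An immersion of a 3-manifold into $\R^{3,19}$ is \textbf{spacelike} if the induced metric is Riemannian, and \textbf{maximal} if in addition its mean curvature is zero. Donaldson \cite{D1} proposed that a compact $G_2$ manifold with a collapsing coassociative K3 fibration is governed by a maximal immersion of the base. This immersion is multivalued because of the monodromy, and it branches along the link of singular fibres. Our purpose is to construct such objects when the base is the three-sphere.

The global problem is as follows (see \cite{D1}\cite{DS}\cite{Yan}). Let $L$ be a link in a closed 3-manifold $B$. Let $\HH$ be a flat bundle over $B\setminus L$ with fibre $\R^{3,19}$ and monodromy in $O(\Lambda)$, such that each meridian acts as the reflection in some $\delta\in\Lambda$ with $\langle\delta,\delta\rangle=-2$. Let $H^1(B;\HH)\subset H^1(B\setminus L;\HH)$ consist of the classes which restrict to zero on the meridians. Such a class determines a flat affine bundle modelled on $\HH$, in which the meridians act by affine reflections. The closed 1-forms in the class are the derivatives $dh$ of the sections of this bundle.

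We call $h$ a \textbf{branched maximal section} if it is maximal over $B\setminus L$ and has the following form near $L$. In coordinates $(w,t)\in\C\times\R$ with $L=\{w=0\}$, it is a smooth function of $(z,t)$, where $z^2=w$; the map $z\mapsto-z$ acts on it by the reflection; and
\begin{equation}\label{branched}
h=h_0(t)+\re\big(h_2(t)z^2\big)+\re\big(b(t)z^3\big)\delta+O(|z|^4),\qquad b(t)\neq0.
\end{equation}
Here $h_0',\re h_2,\im h_2$ must span a positive 3-plane in $\delta^\perp$, which we regard as the tangent plane of $h$ at that point of $L$. The section \textbf{avoids excess $(-2)$-classes} if no $(-2)$-class is orthogonal to any of its tangent planes, apart from $\pm\delta$ along $L$. This says that the tangent planes are periods of hyperk\"ahler K3 surfaces, smooth over $B\setminus L$ and with one node over $L$.

Our input is algebraic. A \textbf{block} consists of a smooth projective threefold $Z$ with a K\"ahler class, a morphism $Z\to\mathbb{P}^1$ whose fibre $S$ over $\infty$ is a smooth K3 surface, and a nowhere zero meromorphic 3-form $\Omega$ with polar divisor $S$. We require each singular fibre to have exactly one singular point, an ordinary double point. Write $\kappa$ for the restriction of the K\"ahler class to the fibres, and $\varpi=-i[\operatorname{Res}_S\Omega]\in H^{2,0}(S)$. A \textbf{matching} of two blocks $Z_\pm$ is an isometry $H^2(S_+,\Z)\cong H^2(S_-,\Z)$ under which
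\begin{equation}\label{matching}
\kappa_+=\re\varpi_-,\qquad \kappa_-=\re\varpi_+,\qquad \im\varpi_+=-\im\varpi_-.
\end{equation}
This is the condition used in the twisted connected sum construction \cite{K1}\cite{CHNP}. Let $\Sigma_\pm\subset\C$ be the sets of critical values. Regarding $S^3$ as a union of two solid tori, we get a link $L=(S^1\times\Sigma_+)\cup(\Sigma_-\times S^1)$. The matching joins the second cohomology bundles of the two fibrations into a flat bundle $\HH$ over $S^3\setminus L$.

\begin{thm}\label{main}
For every matching pair of blocks, there is a non-empty open set of classes in $H^1(S^3;\HH)$ whose affine bundles admit branched maximal sections avoiding excess $(-2)$-classes. The monodromy of $\HH$ fixes no positive vector.
\end{thm}

The open set contains the explicit classes $[\sigma_T]$ of Section \ref{neck} for all large $T$. A Fano threefold with very ample anticanonical bundle gives a block by blowing up the base curve of a generic pencil through any chosen smooth anticanonical surface. So the theorem applies to the matchings between such threefolds found in \cite{K1}\cite{CHNP}. The simplest case is that of two pencils of quartics.

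\begin{cor}\label{quartic}
There is a $154$-parameter family of branched maximal sections over $S^3$, branched along a link with $216$ components and avoiding excess $(-2)$-classes, whose monodromy fixes no non-zero vector of $\R^{3,19}$.
\end{cor}

Without branching or monodromy, Li \cite{Li} solved the Dirichlet problem for maximal graphs with arbitrary smooth acausal data. On a closed base much less was known. The period map of a K3-fibred Calabi--Yau threefold gives a branched maximal section over $S^2$ \cite{D2}, and hence one over $S^1\times S^2$. These have a parallel positive vector and correspond to holonomy $SU(3)$. Yan \cite{Yan} singles out existence over a compact base, especially with the condition on $(-2)$-classes, as a challenging problem. To our knowledge Theorem \ref{main} gives the first solutions over a simply connected closed 3-manifold.

We glue two product solutions along a long neck. This follows Kovalev's construction and its fibration picture \cite{K1}\cite{K2}, which also underlies \cite{D1}. Three points require attention.
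\begin{itemize}
\item \textbf{The link is an unknown.} The linearised equation produces terms of size $|w|^{1/2}$, which violate the spacelike condition and must be absorbed by moving $L$. For $\Z/2$ harmonic functions, 1-forms and spinors, this leads to a loss of derivatives which is treated by Nash--Moser theory \cite{D3}\cite{Yan}\cite{Parker}. We work instead with a $C^{1,\gamma}$ link, extend its motion by mollifying at the scale $|w|$, and let the leading term of the section follow the conformal structure normal to $L$. The ordinary inverse function theorem then applies. A related frequency dependent extension appears in Parker's work \cite{Parker2}.

\item \textbf{The neck is long.} The linearised operator is controlled by the definiteness of the second variation of volume, as in \cite[Section 2]{Li}. Its inverse grows polynomially with the length of the neck, while the gluing error decays exponentially.

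\item \textbf{The solution is at first only $C^{1,\gamma}$ along the link.} We recover smoothness by Angenent's parameter trick \cite{Angenent} and a partial hodograph transform, of the kind used for thin obstacles and branch sets in \cite{KPS}\cite{Krummel}.
\end{itemize}

\begin{rmk}
We do not construct $G_2$ metrics here. Theorem \ref{main} supplies the hypothesis of Donaldson's conjecture \cite{D1}, which then predicts collapsing torsion free $G_2$-structures on the corresponding twisted connected sums. Nor do we claim that the global uniqueness and volume maximising properties of \cite{Li} hold for branched sections.
\end{rmk}

\begin{Notation}
Near $L$ we put $r=|w|$, and $D$ denotes derivatives in $(w,t)$. A function on $\{r>0\}$ is \textbf{even} if it is single valued, and \textbf{odd} if it changes sign around $L$. We write $\phi=O_\infty(r^d)$ if $|D^k\partial_t^l\phi|\leq C_{k,l}r^{d-k}$ for all $k,l$. The flat connection on $\HH$ is $\nabla$. A spacelike section $F$ has induced metric $g$, second fundamental form $A$ and mean curvature $\vec H(F)=\Delta_gF$. Throughout, $\gamma=3/4$, and constants $C$ are independent of the neck length $T$.
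\end{Notation}

\section{Approximate solutions}

\subsection{Product solutions}

Fix a block. If $y$ is a local coordinate on the base, write $\Omega=dy\wedge\Omega_y$. Then $\lambda=[\Omega_y]dy$ is a holomorphic 1-form on $\C\setminus\Sigma$ with values in the complex second cohomology of the fibres. On $S^1\times(\C\setminus\Sigma)$ consider the closed form
\[
\sigma=\kappa\,d\theta+\re\lambda,\qquad\theta\in\R/2\pi\Z.
\]
The class $[\Omega_y]$ is null, orthogonal to $\kappa$, and pairs positively with its conjugate. So a local primitive $h$ of $\sigma$ is the orthogonal product of a spacelike line with a conformal harmonic spacelike surface. In particular $h$ is maximal.

Near $\infty$ take a coordinate $y=e^{-s-i\theta'}$ vanishing at $\infty$. Then $\lambda-\varpi(d\theta'-i\,ds)$ is holomorphic at $y=0$, so
\begin{equation}\label{end}
\sigma=\kappa\,d\theta+\re\varpi\,d\theta'+\im\varpi\,ds+d\psi_\infty,
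\end{equation}
where $\psi_\infty$ and all its derivatives are $O(e^{-s})$.

\begin{lem}\label{localform}
Near each component of $S^1\times\Sigma$ there are coordinates $(w,t)\in\C\times\R/\ell\Z$, and a parallel orthogonal splitting $\HH=\R^3\oplus\R^{18}\oplus\R\delta$ with positive first summand, such that
\begin{equation}\label{model}
h=(w,t,u_0(w),f_0(w)),\qquad u_0=O(r^2),\qquad f_0=\re(bw^{3/2})+O_\infty(r^{5/2}).
\end{equation}
Here $u_0$ is smooth and even, $f_0$ is the odd coefficient of $\delta/\sqrt2$, and $b\neq0$ is constant. The section $h$ avoids excess $(-2)$-classes, and no $(-2)$-class is orthogonal to its limiting tangent plane at infinity.
\end{lem}

\begin{proof}
Centre $y$ at the critical value. After the base change to $y^{1/2}$ the family has a simultaneous resolution \cite{Atiyah}. So $[\Omega_y]$ is holomorphic in $y^{1/2}$, and its value at $0$ is the period of the minimal resolution of the nodal fibre. By the Picard--Lefschetz formula, its component in $\delta^\perp$ is even and its $\delta$ component is odd. In Morse coordinates, the integral of $\Omega_y$ over the vanishing sphere of $x_1^2+x_2^2+x_3^2=y$ is $y^{1/2}$ times a non-vanishing holomorphic function.

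Let $\R^3$ be spanned by $\kappa$ and the real and imaginary parts of $[\Omega_0]$, and let $(w,t)$ be the projection of $h$ to this space. Then $t$ is a multiple of $\theta$, and $w=c_0y+O(|y|^2)$ is a smooth function of $y$ with $c_0\neq0$. This gives (\ref{model}).

A $(-2)$-class $e$ orthogonal to the period of a K3 surface is effective up to sign, by Riemann--Roch. On a smooth fibre, including $S$, this forces $\langle\kappa,e\rangle\neq0$. On the resolution of a nodal fibre, $\kappa$ has positive degree on every curve except the exceptional one. There $\langle\kappa,e\rangle=0$ forces $e=\pm\delta$.
\end{proof}

\subsection{Joining the ends}\label{neck}

Take a matching pair. Identify the two ends by $\theta'_\pm=\theta_\mp$ and $s_-=2T-s_+$. The resulting manifold is $B=S^3$. By (\ref{matching}) the constant terms in (\ref{end}) agree. Cutting off each $\psi_\infty$ over the band $T-2\leq s_\pm\leq T-1$ gives a closed form $\sigma_T=dh_T$. For large $T$ the section $h_T$ is spacelike. Its mean curvature is supported in the two bands, where it is $O(e^{-T})$ with all derivatives.

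\begin{lem}\label{parallel}
The space $K$ of parallel sections of $\HH$ is negative definite, and $\sigma_T$ takes values in $K^\perp$.
\end{lem}

\begin{proof}
For $n\in K$, the holomorphic 1-form $\langle\lambda_\pm,n\rangle$ is bounded near $\Sigma_\pm$, so it extends to $\mathbb P^1$ with at most one simple pole. It therefore vanishes. Thus $n$ is orthogonal to $\varpi_\pm$ and to both functions $\psi_\infty$, and by (\ref{matching}) to $\kappa_\pm$. So $n$ is orthogonal to the image of $\sigma_T$, which is a positive 3-plane.
\end{proof}

This proves the last sentence of Theorem \ref{main}. The meridians generate $H_1(S^3\setminus L)$, so $H^1(B;K)=0$. Also $K$ is orthogonal to every vanishing class $\delta$. Until Section \ref{excess} we may therefore replace $\HH$ by $K^\perp$. It has signature $(3,m)$ and \textbf{no non-zero parallel sections}, and the middle summand in Lemma \ref{localform} becomes $\R^{m-1}$.

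On a punctured tubular neighbourhood of a component of $L$, the odd line bundle has no cohomology. Hence every class in $H^1(B;\HH)$ has a representative $\tau$ which equals $c\,dt$ on each of a fixed collection of disjoint tubes, for constant vectors $c\in\delta^\perp$. Passing from $\sigma_T$ to $\sigma_T+\tau$ adds $ct$ to the expression (\ref{model}).

\section{Dirichlet problem near the branch locus}

In this section we work on one tube $\{r\leq\rho\}$ and perturb the graph of $U_0=(u_0,f_0)$, allowing the branch locus to move. Put $N=\R^{m-1}\oplus\R\delta$. The radius $\rho$ will be fixed in Proposition \ref{dirichlet}.

\subsection{Function spaces}

Let $C^k_d$ be the space of even or odd functions on the punctured tube with finite norm
\[
\sup_x\ r(x)^{-d}\norm{\phi(x+r(x)\,\cdot\,)}_{C^{k,\gamma}(B_{1/2})},
\]
where the balls are intersected with the tube. For even functions define
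\[
\AAA=\{a\in C^0:\ Da\in C^0_{\gamma-1}\},\qquad \mathcal U=\{u\in C^1:\ Du\in\AAA\},
\]
with the evident norms; $C^0$ and $C^1$ refer to the whole tube. Then $\AAA$ is a Banach algebra contained in $C^0_0$. Integration along paths shows that $\AAA\subset C^\gamma$, and that
\begin{equation}\label{tracezero}
\norm{a}_{C^0_\gamma}\leq C\norm{a}_\AAA\qquad\text{if }a|_L=0.
\end{equation}

Fix an even function $\varrho\in C_c^\infty(\R)$ of integral one, and extend functions on $L$ by
\[
\tilde v(w,t)=\int v(t+rs)\varrho(s)\,ds.
\]
The extension is smooth for $r>0$, commutes with scalings and with translations in $t$, and reproduces affine functions. Differentiating the kernel gives, for $\beta\in C^\gamma$ and $v\in C^{1,\gamma}$,
\begin{equation}\label{extension}
\begin{gathered}
\tilde\beta-\beta=O(r^\gamma),\qquad D^k\tilde\beta=O(r^{\gamma-k})\quad(k\geq1),\\
\tilde v-v=O(r^{1+\gamma}),\qquad D_w\tilde v=O(r^\gamma),\qquad D^k\tilde v=O(r^{1+\gamma-k})\quad(k\geq2).
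\end{gathered}
\end{equation}
In particular $\tilde\beta\in\AAA$ and $\tilde v,\ \bar w\tilde\beta\in\mathcal U$. Let $\chi=\chi(r/\rho)$ be a cutoff function, equal to $1$ for $r\leq\rho/4$ and to $0$ for $r\geq\rho/2$.

\subsection{The flat model}

\begin{lem}\label{flat}
Let $\rho=1$ and $\ell\geq1$. The following maps are isomorphisms, with bounds independent of $\ell$.
\begin{enumerate}
\item On even functions, $u\mapsto(\Delta u,u|_{r=1})$, from $\mathcal U$ to $C^0_{\gamma-1}\times C^{2,\gamma}$.
\item For complex functions $a,\beta$ on $L$ and odd real $\phi$,
\[
(a,\beta,\phi)\mapsto\Big(\Delta\big(\chi\re(\tilde aw^{1/2}+\tilde\beta w^{3/2})+\phi\big),\ \phi|_{r=1}\Big),
\]
from $C^{1,\gamma}\times C^\gamma\times C^2_{3/2+\gamma}$ to $C^0_{\gamma-1/2}\times C^{2,\gamma}$.
\end{enumerate}
\end{lem}

\begin{proof}
Both maps are bounded by (\ref{extension}). We use the standard estimate for Newtonian potentials in the following form. Let $G$ be bounded on a ball in $\R^{n}$, $n\geq3$, and satisfy $|\Delta G|\leq Cr^{d-2}$ away from a line, where $r$ is the distance to the line, $d\in(0,2)\setminus\{1\}$ and $n+d>3$. Then $G$ is bounded in $C^d$ on a smaller ball, where $C^d=C^{1,d-1}$ if $d>1$. Indeed the integral of $r^{d-2}$ over any ball of radius $s$ is $O(s^{n-2+d})$, so the potential is $C^d$, and a line is removable for bounded harmonic functions.

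Let $(\eta,\psi)$ be data of norm one. In the first case $\eta\in L^2$, so there is a weak solution $u$, bounded by $C(2-r^{1+\gamma})$. The potential estimate gives $u\in C^{1,\gamma}$. Now subtract the affine Taylor polynomial at the nearest point of $L$, and apply Schauder estimates on the balls $B(x,r/2)$ and at the boundary. This gives $u\in\mathcal U$. Uniqueness follows from the maximum principle.

In the second case, solve $\Delta\Phi=\eta$ for odd $\Phi$ on $\{\epsilon\leq r\leq1\}$, with boundary values $\psi$ on $r=1$ and $0$ on $r=\epsilon$. With $w=re^{i\vartheta}$, decompose
\[
\Phi=\re(\Phi_1e^{i\vartheta/2})+\re(\Phi_3e^{3i\vartheta/2})+\Phi_5,
\]
where $\Phi_5$ contains the frequencies of modulus at least $5/2$. Let $n_j(r,t)$, $j=1,3,5$, be the $L^2(d\vartheta)$ norms of the three terms. Where $n_j>0$,
\[
\Delta n_j\geq\frac{j^2}{4r^2}n_j-Cr^{\gamma-1/2}.
\]
Since $3/2<3/2+\gamma<5/2$, large multiples of $2r^{1/2}-r^{3/2+\gamma}$, $2r^{3/2}-r^{3/2+\gamma}$ and $r^{3/2+\gamma}$ are supersolutions for $j=1,3,5$ respectively. Letting $\epsilon\to0$ along a subsequence, we obtain a solution with
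\[
n_1\leq Cr^{1/2},\qquad n_3\leq Cr^{3/2},\qquad n_5\leq Cr^{3/2+\gamma}.
\]

Regard $G_1=r^{-1/2}\Phi_1$ as a rotationally symmetric function on $\R^3\times\R$, and $G_3=r^{-3/2}\Phi_3$ as one on $\R^5\times\R$. They are bounded, and their Laplacians in these spaces are $O(r^{\gamma-1})$ and $O(r^{\gamma-2})$. Hence $G_1\in C^{1,\gamma}$ and $G_3\in C^\gamma$. Let $a,\beta$ be their values on the axis. By rotational symmetry $G_1-a=O(r^{1+\gamma})$, and also $G_3-\beta=O(r^\gamma)$. It follows from (\ref{extension}) that
\[
\phi=\Phi-\chi\re(\tilde aw^{1/2}+\tilde\beta w^{3/2})
\]
has $L^2(d\vartheta)$ norm $O(r^{3/2+\gamma})$, and that $\Delta\phi$ is bounded in $C^0_{\gamma-1/2}$. The local estimates from $L^2$ to $C^{2,\gamma}$ bound $\phi$ in $C^2_{3/2+\gamma}$.

For an element of the kernel, $\Phi=\chi\re(\tilde aw^{1/2}+\tilde\beta w^{3/2})+\phi$ has subharmonic modulus and vanishes at $r=0$ and $r=1$. So $\Phi=0$. Comparing orders as $r\to0$ gives $a=0$, then $\beta=0$, then $\phi=0$.
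\end{proof}

\subsection{The nonlinear operator}

The unknown is $\xx=(v,\beta,\xi)$, where $v,\beta$ are complex functions on $L$ and $\xi=(u,\phi)$ is a section of $N$, split into its even and odd components. We use the Banach spaces
\[
\mathcal X=C^{1,\gamma}\times C^\gamma\times\big(\mathcal U\oplus C^2_{3/2+\gamma}\big),\qquad \mathcal Y=C^0_{\gamma-1}\oplus C^0_{\gamma-1/2},
\]
where $\mathcal Y$ again consists of sections of $N$, even and odd. For small $\xx$ and small $c\in\delta^\perp$, define $F=(P,f)\in\delta^\perp\oplus\R\delta$ by
\begin{equation}\label{ansatz}
\begin{split}
P&=(w+\chi\tilde v,\ t,\ u_0+u)+ct,\\
f&=f_0+\phi+\chi\re\big((b+\tilde\beta)\zeta^{3/2}-bw^{3/2}\big),\qquad\zeta=w+\tilde\mu\bar w.
\end{split}
\end{equation}
The function $\mu\in C^\gamma(L)$ is determined by $P$. It is the small root of the quadratic equation
\begin{equation}\label{mu}
g^{-1}(dw+\mu\,d\bar w,\ dw+\mu\,d\bar w)=0\quad\text{along }L.
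\end{equation}
Here $g|_L=\langle dP,dP\rangle$, since $df$ vanishes on $L$. For $c=0$ we have
\[
g|_L=|dw+v'dt|^2+dt^2-|du|^2,
\]
so $g^{-1}(dw,dw)$, and hence $\mu$, vanishes to second order at $\xx=0$.

Let $\pr_N$ be the orthogonal projection to $N$, and put
\[
\EE(\xx,c)=\pr_N\vec H(F).
\]
The kernel of $\pr_N$ is positive definite and the normal spaces of $F$ are negative definite. So $\EE=0$ if and only if $F$ is maximal.

\begin{lem}\label{smoothmap}
For small $\rho$, the map $\EE$ is smooth from a neighbourhood of the origin in $\mathcal X\times\delta^\perp$ to $\mathcal Y$. Its derivative in $\xx$ at the origin is $\xx\mapsto\JJ\hat\xi$, where $\JJ$ is the linearisation at $U_0$ of the operator $U\mapsto\Delta_gU$ on graphs, and
\begin{equation}\label{hat}
\hat\xi=\xi+\big(0,\chi\re(\tilde\beta w^{3/2})\big)-\chi\tilde v\cdot D_wU_0.
\end{equation}
\end{lem}

\begin{proof}
The quantities $dP\in\AAA$, $\mu\in C^\gamma$, $\zeta\in\mathcal U$, $\zeta^d=w^d(1+\tilde\mu\bar w/w)^d\in C^2_d$ and $f\in C^2_{3/2}$ all depend smoothly on $(\xx,c)$. Hence so do $g=\langle dP,dP\rangle-df^2$ and $g^{-1}$, as elements of $\AAA$. Consider
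\[
\vec H(F)=g^{ij}F_{ij}-g^{kl}\langle g^{ij}F_{ij},F_l\rangle F_k.
\]
We have $\langle F_{ij},F_l\rangle\in C^0_{\gamma-1}$. So the even part of $\vec H$ lies in $C^0_{\gamma-1}$, and the odd part equals $g^{ij}f_{ij}$ modulo $C^0_{\gamma-1/2}$. By (\ref{model}) and (\ref{extension}), again modulo $C^0_{\gamma-1/2}$,
\[
g^{ij}f_{ij}\equiv\tfrac34\chi\re\big((b+\tilde\beta)\zeta^{-1/2}\,g^{ij}\zeta_i\zeta_j\big).
\]
Each discarded term is a product of smoothly varying factors whose weights add up to at least the stated one. Now $g^{ij}\zeta_i\zeta_j$ is a smooth map into $\AAA$, and it vanishes on $L$ by (\ref{mu}). By (\ref{tracezero}) it is a smooth map into $C^0_\gamma$. This proves the first assertion.

Since $\mu$ has zero derivative in $\xx$ at the origin, the first variation of $F$ is $dh(\chi\tilde v)+\hat\xi$. The first term is tangential, and does not change the mean curvature because $h$ is maximal.
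\end{proof}

\subsection{Local solvability}

\begin{prop}\label{dirichlet}
(\textbf{Dirichlet problem with free branch locus}) If $\rho$ is small, then $\xx\mapsto(\JJ\hat\xi,\xi|_{r=\rho})$ is an isomorphism $\mathcal X\to\mathcal Y\times C^{2,\gamma}$. Consequently, for small $\psi\in C^{2,\gamma}$ and small $c$, the problem
\[
\EE(\xx,c)=0,\qquad\xi|_{r=\rho}=\psi
\]
has a unique small solution, depending smoothly on $(\psi,c)$.
\end{prop}

\begin{proof}
Dilate the domain and the target by $\rho^{-1}$. The tube now has radius $1$ and length $\ell/\rho$, and
\[
u_0=O_\infty(\rho r^2),\qquad f_0=\rho^{1/2}\re(bw^{3/2})+O_\infty(\rho^{3/2}r^{5/2}).
\]
On graphs, $\Delta_gU=g^{ij}U_{ij}+g^{kl}(g^{ij}U_{ij}\cdot U_l)U_k$, whose coefficients are even analytic functions of $DU$. Therefore
\[
\JJ=\Delta+P_2D^2+P_1D,\qquad P_2=O_\infty(\rho r),\qquad P_1=O_\infty(\rho).
\]
The operator is equivariant under $f\mapsto-f$. So every monomial in an entry of $P_1$ which exchanges even and odd components contains a derivative of $u_0$ and a derivative of $f_0$. These entries are $O_\infty(\rho^{3/2}r^{1/2})$. It follows that $\JJ-\Delta$ maps $\mathcal U\oplus C^2_{3/2}$ to $\mathcal Y$ with norm $O(\rho)$. This deals with the first two terms of (\ref{hat}).

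For the third term, put $V=\chi\tilde v$. Translation invariance gives $\JJ(\partial_\alpha U_0)=0$, where $\partial_1,\partial_2$ are the derivatives in the $w$-plane. Hence
\[
\begin{split}
\JJ(V^\alpha\partial_\alpha U_0)={}&(\Delta V^\alpha)\partial_\alpha U_0+2DV^\alpha\cdot D\partial_\alpha U_0\\
&+P_2*(D^2V*DU_0+DV*D^2U_0)+P_1*DV*DU_0,
\end{split}
\]
where $*$ denotes contractions. The norms of $DV$ in $C^0_0$ and of $D^2V$ in $C^0_{\gamma-1}$ are at most $C\norm v_{C^{1,\gamma}}$. The leading term of $f_0$ contributes exactly $\Delta\big(\tfrac32\rho^{1/2}\re(bVw^{1/2})\big)$ to the first line. The term $u_0$ contributes an even function of norm $O(\rho\norm v)$ in $C^0_0$. Everything else has norm $O(\rho^{3/2}\norm v)$ in $C^0_{1/2}$.

In terms of the variable $a=-\frac32\rho^{1/2}bv$, our map thus differs from the isomorphism of Lemma \ref{flat} by an operator of norm $O(\rho^{1/2})$. It is invertible for small $\rho$. The last assertion follows from Lemma \ref{smoothmap} and the implicit function theorem.
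\end{proof}

\section{Second variation and existence of solutions}

Fix $\rho$ as in Proposition \ref{dirichlet} for all components of $L$, so small that the tubes are disjoint and $|Df_0|\geq C^{-1}r^{1/2}$ on each. The Grassmannian of maximal negative subspaces is contractible. We can therefore extend $N$ to a smooth negative definite subbundle of $\HH$ of rank $m$, which is constant on the neck $\{s_\pm\geq s_0\}$ and is independent of $T$ elsewhere. Reversing the sign of the form on $N$ gives a positive definite norm on $\HH$. It is equivalent, uniformly in $T$, to the norm obtained by reversing the sign on the normal bundle of $h_T$. The normal projection $\xi\mapsto\xi^\perp$ and $\pr_N$ are uniformly invertible maps between $N$ and that bundle.

Let $\mathcal X_T$ consist of the triples $\xx=(v,\beta,\xi)$, with $v,\beta$ defined on all of $L$ and $\xi$ a section of $N$ over $B\setminus L$. We use the norm of $\mathcal X$ on the tubes and the uniform $C^{2,\gamma}$ norm on $\{r\geq\rho/2\}$, by which we mean the complement of the half-size tubes. Define $\mathcal Y_T$ in the same way. Let $F$ be given by (\ref{ansatz}) with $c=0$ on the tubes, and by $h_T+\xi$ elsewhere, and put $\EE_T(\xx)=\pr_N\vec H(F)$. The geometry outside the tubes is uniformly bounded. With Lemma \ref{smoothmap} this gives
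\begin{equation}\label{quadratic}
\norm{\EE_T(0)}\leq Ce^{-T},\qquad\norm{D^2\EE_T}\leq C\ \text{ on a ball of fixed radius}.
\end{equation}

\subsection{Inverting the linearised operator}

The Jacobi operator on normal fields along $h_T$ is
\[
J\nu=\Delta^\perp\nu+\sum_{i,j}\langle A(e_i,e_j),\nu\rangle A(e_i,e_j).
\]
The normal bundle is negative definite, so for $\nu$ compactly supported in $B\setminus L$,
\begin{equation}\label{energy}
\int\langle J\nu,\nu\rangle=\int|(\nabla\nu)^\perp|^2+|(\nabla\nu)^\top|^2\ \geq\ C^{-1}\norm{\nabla\nu}^2_{L^2}.
\end{equation}
Extend $\JJ$ to $B\setminus L$ by $\JJ\xi=\pr_NJ(\xi^\perp)$, and put $\hat\xi=\xi$ outside the tubes. The first variation of the mean curvature in the direction $\xi$ is $J(\xi^\perp)$, plus terms linear in $\vec H$ and $\nabla\vec H$. So this agrees with the previous $\JJ$ on the tubes, and
\begin{equation}\label{linearerror}
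\|D\EE_T(0)\xx-\JJ\hat\xi\|_{\mathcal Y_T}\leq Ce^{-T}\norm\xx_{\mathcal X_T}.
\end{equation}

\begin{lem}\label{poincare}
Every smooth section $\nu$ of $\HH$ with compact support in $B\setminus L$ satisfies $\norm\nu_{L^2}\leq CT\norm{\nabla\nu}_{L^2}$.
\end{lem}

\begin{proof}
Let $B_\pm$ be the solid tori cut off at $s_\pm=s_0+1$, and let $K_\pm$ be the spaces of parallel sections over $B_\pm\setminus L$. This set is covered by finitely many Lipschitz domains on which $\HH$ is trivial; near $L$ we can use sectors of the tubes. By Rellich compactness there are $n_\pm\in K_\pm$ with
\[
\norm{\nu-n_\pm}_{L^2(B_\pm)}\leq C\norm{\nabla\nu}_{L^2}.
\]
On the neck $\HH$ is trivial, and by Cauchy--Schwarz the averages of $\nu$ over any two cross sections differ by at most $CT^{1/2}\norm{\nabla\nu}_{L^2}$. The same bound follows for $|n_+-n_-|$. Since $K_+\cap K_-=0$, it also holds for $|n_\pm|$, and hence for all the averages. The Poincar\'e inequality on the cross sections and integration along the neck finish the proof.
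\end{proof}

\begin{prop}\label{inverse}
(\textbf{Linear estimate}) For large $T$, the map $\xx\mapsto\JJ\hat\xi$ is an isomorphism $\mathcal X_T\to\mathcal Y_T$ whose inverse has norm at most $CT^3$.
\end{prop}

\begin{proof}
Let $\mathcal W$ be the completion of the compactly supported normal fields in the energy (\ref{energy}). For any $\xx$, the field $\hat\xi^\perp$ is bounded and its derivative is $O(r^{-1/2})$. Logarithmic cutoff functions show that it belongs to $\mathcal W$. If $\JJ\hat\xi=0$, then $\hat\xi^\perp$ has zero energy, so $\hat\xi=0$. Proposition \ref{dirichlet} then gives $\xx=0$.

Now let $\eta\in\mathcal Y_T$ have norm one, and let $\eta'$ be the normal field with $\pr_N\eta'=\eta$. Since $r^{\gamma-1}$ is square integrable, $\norm{\eta'}_{L^2}\leq CT^{1/2}$. By (\ref{energy}) and Lemma \ref{poincare}, there is a weak solution $\nu\in\mathcal W$ of $J\nu=\eta'$, with $\norm\nu_{L^2}\leq CT^{5/2}$. Write $\nu=\xi_1^\perp$ for a section $\xi_1$ of $N$. Interior estimates bound $\xi_1$ in $C^{2,\gamma}$ by $CT^{5/2}$ on $\{r\geq\rho/2\}$.

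On each tube, Proposition \ref{dirichlet} provides $\xx$ of norm at most $CT^{5/2}$, with $\JJ\hat\xi=\eta$ and $\xi=\xi_1$ on the boundary. The difference $\nu-\hat\xi^\perp$ solves the homogeneous equation in the punctured tube and vanishes on $r=\rho$. It is a limit in energy of fields compactly supported in the open punctured tube. So it has zero energy, and vanishes. Hence $\hat\xi=\xi_1$ on the tube, and the local solutions fit together with $\xi_1$ to give the required element of $\mathcal X_T$.
\end{proof}

\subsection{Perturbation to an exact solution}

\begin{prop}\label{existence}
(\textbf{Existence}) For large $T$ there is $\xx_T$ with $\EE_T(\xx_T)=0$ and $\norm{\xx_T}\leq CT^3e^{-T}$. The solution persists, and varies continuously, when $[\sigma_T]$ is replaced by any sufficiently close class in $H^1(B;\HH)$. The resulting sections $F$ are smooth and maximal over $B\setminus L$.
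\end{prop}

\begin{proof}
By Proposition \ref{inverse} and (\ref{linearerror}), $D\EE_T(0)$ has an inverse of norm at most $CT^3$. By (\ref{quadratic}), the map $\xx\mapsto\xx-D\EE_T(0)^{-1}\EE_T(\xx)$ is a contraction of a ball of radius $CT^3e^{-T}$, for a suitable $C$ and large $T$. Let $\xx_T$ be its fixed point. The derivative $D\EE_T(\xx_T)$ is still invertible.

Choose representatives $\tau$ as in Section \ref{neck}, depending linearly on their classes. Replace $h_T$ by a section with derivative $\sigma_T+\tau$, using (\ref{ansatz}) with the corresponding $c$ on each tube. This gives a smooth finite dimensional family of maps $\mathcal X_T\to\mathcal Y_T$ near $\xx_T$, to which the implicit function theorem applies.

Away from $L$, the functions $\tilde v,\tilde\beta,\tilde\mu$ are smooth, and the equation is a quasilinear elliptic system for $\xi\in C^{2,\gamma}$. So $F$ is smooth there.
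\end{proof}

\section{Regularity and excess classes}

\subsection{Smoothness on the double cover}

On each tube, the sections just found are small solutions of the Dirichlet problem in Proposition \ref{dirichlet}, with smooth boundary values $\psi$. We now show that such a solution has the form (\ref{branched}). Write $F=(X,U)\in\R^3\oplus N$ and $U=(U^{ev},f)$.

\begin{lem}\label{tangential}
The functions $v,\beta,\mu$ are smooth. Near $L$, the map $X$ is a smooth local diffeomorphism, and
\begin{equation}\label{conormal}
U^{ev}=u_1+O_\infty(r^{1+\gamma}),\qquad f=\re\big((b+\tilde\beta)\zeta^{3/2}\big)+O_\infty(r^{3/2+\gamma}),
\end{equation}
where $u_1$ is affine in $w$ with coefficients smooth in $t$.
\end{lem}

\begin{proof}
The Dirichlet problem is invariant under translation in $t$, and the translates of $\psi$ form a smooth curve in $C^{2,\gamma}$. By the uniqueness and smooth dependence in Proposition \ref{dirichlet}, the translates of $\xx$ form a smooth curve in $\mathcal X$. So $\partial_t^l\xx\in\mathcal X$ for all $l$. In particular $v$, $\beta$, the 1-jet of $u$ along $L$, and therefore $\mu$, are smooth. Their extensions are smooth and even in $r$, hence smooth in $(w,t)$. This proves the claim about $X$.

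Let $u_1$ be the first order Taylor polynomial of $U^{ev}$ in $w$, let $f_1=\re((b+\tilde\beta)\zeta^{3/2})$, and let $u_2,f_2$ be the remainders. We show by induction that $u_2\in C^k_{1+\gamma}$ and $f_2\in C^k_{3/2+\gamma}$ near $L$, together with all their $t$-derivatives. We know this for $k=2$. Maximality says that $g^{ij}F_{ij}=Y^qF_q$ for a vector field $Y$, and the $\R^3$ component gives $Y=(DX)^{-1}g^{ij}X_{ij}$. Thus
\[
g^{ij}(u_2)_{ij}=Y\cdot DU^{ev}-g^{ij}(u_1)_{ij},\qquad g^{ij}(f_2)_{ij}=Y\cdot Df-g^{ij}(f_1)_{ij}.
\]
The inductive hypothesis gives $g\in C^{k-1}_0$ and $g-g|_L\in C^{k-1}_\gamma$. Using (\ref{mu}) as in Lemma \ref{smoothmap}, the right hand sides lie in $C^{k-1}_{\gamma-1}$ and $C^{k-1}_{\gamma-1/2}$. The same holds for their $t$-derivatives. Apply Schauder estimates on the balls $B(x,r/2)$ to these equations, and then successively to their $t$-derivatives. This gives the case $k+1$.
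\end{proof}

\begin{prop}\label{regularity}
(\textbf{Regularity along the link}) After composition with a homeomorphism of $B$ which fixes $L$, is smooth away from $L$ and is isotopic to the identity relative to $L$, the sections of Proposition \ref{existence} are branched maximal sections.
\end{prop}

\begin{proof}
Rescale the last linear coordinate on $\R^3$ so that $X=(x^1,x^2,t)$. Regarded as a function of these coordinates, $U$ solves $g^{ij}U_{ij}=0$, where $g$ is a smooth function of $DU$. Put $Q_\alpha=\partial U/\partial x^\alpha$ and $R=\partial U/\partial t$. Write $Q=(Q^{ev},p)$, so that $p\in\R^2$ is the gradient of $f$ along the slices $t=\text{const}$. We will prove that $\Xi=(x,U,Q)$ is a smooth function of $(p,t)$.

\textbf{The hodograph chart.} Let $z^2=w+\mu(t)\bar w$. Since $2\gamma=3/2$, Lemma \ref{tangential} gives
\[
p=\ell_t(z)+O_\infty(|z|^{5/2}),\qquad (x,U,Q^{ev})=(\text{smooth function of }t)+O_\infty(|z|^{3/2}).
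\]
Here $\ell_t$ is real linear and smooth in $t$, and it is invertible because $b+\beta\neq0$. Thus $(p,t)$ is a $C^1$ chart on the double cover near $L$, smooth away from $L$. The derivatives $\partial_t$ at fixed $p$ and at fixed $z$ differ by a vector field $O_\infty(|z|)\partial_z+O_\infty(|z|)\partial_{\bar z}$. So the second expansion holds in this chart too, with $p$ in place of $z$. Denote $\partial_t$ at fixed $p$ by a dot. We conclude that $\Xi,\dot\Xi,\ddot\Xi,\ldots$ are all $C^{1,1/2}$ in $p$, uniformly in $t$, and that $x$ and $Q^{ev}$ have zero $p$-derivative at $p=0$.

\textbf{An elliptic system on the slices.} The chain rule gives $R=\dot U-\dot x^\alpha Q_\alpha$ and
\[
U_{\alpha t}=\dot Q_\alpha-\dot x^\beta U_{\alpha\beta},\qquad U_{tt}=\dot R-\dot x^\alpha\dot Q_\alpha+\dot x^\alpha\dot x^\beta U_{\alpha\beta}.
\]
The equation for $U$ becomes $M^{\alpha\beta}U_{\alpha\beta}=G$, where
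\[
M^{\alpha\beta}=g^{-1}(dx^\alpha-\dot x^\alpha dt,\ dx^\beta-\dot x^\beta dt),\qquad G=-2g^{\alpha t}\dot Q_\alpha-g^{tt}(\dot R-\dot x^\alpha\dot Q_\alpha).
\]
The matrix $M$ is positive definite, and $M,G$ are smooth functions of $\Xi,\dot\Xi,\ddot\Xi$.

Let $j$ be the rotation through a right angle for the metric $M^{-1}$ on the $x$-plane. For each component of $U$, the matrix $\mathsf S=(U_{\alpha\beta})-\frac12GM^{-1}$ is symmetric and trace free for this metric, so $\mathsf Sj=j^T\mathsf S$. From now on $d$ is the differential along a slice. For $p\neq0$ we have
\[
\Theta:=dQ-\tfrac12GM^{-1}dx=\mathsf S\,dx.
\]
The odd component $\Theta^{odd}$ equals $dp$ at $p=0$, so it is invertible nearby. Define a complex structure on the $p$-plane by $\iota=(\Theta^{odd})^{-1}j^T\Theta^{odd}$. It is a smooth function of $M$, $G$ and $dx$. The relation $\mathsf Sj=j^T\mathsf S$ gives
\[
dx\circ\iota=j\circ dx,\qquad\Theta^{ev}\circ\iota=j^T\circ\Theta^{ev}
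\]
for $p\neq0$, and by continuity at $p=0$. Evaluate these identities on $\partial_1=\partial/\partial p^1$. We get a determined first order system
\begin{equation}\label{slice}
\mathcal F(dW;M,G)=0,\qquad W=(x,Q^{ev}),
\end{equation}
with $\mathcal F$ smooth. At $p=0$ both $dx$ and $\Theta^{ev}$ vanish, so the variation of $\iota$ does not enter the linearisation in $dW$. That linearisation is triangular, with diagonal entries $\partial_{\iota\partial_1}-j\partial_1$ and $\partial_{\iota\partial_1}-j^T\partial_1$. These are Cauchy--Riemann operators. Hence (\ref{slice}) is elliptic near $p=0$.

\textbf{Bootstrap.} Suppose that $\Xi$ and all its $t$-derivatives are $C^{k,1/2}$ in $p$, uniformly in $t$, for some $k\geq1$. Then so are $M$, $G$ and their $t$-derivatives. Difference quotients in $p$ and the Schauder estimates for elliptic systems \cite{Morrey} give $W\in C^{k+1,1/2}$. Differentiating (\ref{slice}) successively in $t$ yields linear elliptic systems for $\dot W,\ddot W,\ldots$, with coefficients and right hand sides in $C^{k,1/2}$. So these are $C^{k+1,1/2}$ as well. The identity $dU=Q_\alpha dx^\alpha$ gives the same for $U$ and its $t$-derivatives. By induction $\Xi$ is smooth.

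\textbf{Normal form.} Put $z'=\ell_t^{-1}(p)=z+O_\infty(|z|^{5/2})$. Then $F$ is smooth and equivariant in $(z',t)$. Its even part is an affine function of $z'^2,\bar z'^2$ up to $o(|z'|^2)$, and its odd part is $\re((b+\beta)z'^3)+o(|z'|^3)$. By Taylor's theorem and parity, this is (\ref{branched}). The 3-plane there is the image of $dP$ along $L$, which is positive.

Finally $w'=z'^2=w+\mu\bar w+O_\infty(r^{1+\gamma})$, and $\mu$ is small. For small $\epsilon$, the map $(w,t)\mapsto(w+\chi(r/\epsilon)(w'-w),t)$ is therefore $C^1$-close to the identity. Composing $F$ with its inverse makes $w'$ the coordinate near $L$, as required.
\end{proof}

\subsection{Proof of the main results}\label{excess}

We return to the full bundle $\HH$ with its lattice.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{parallel} and Propositions \ref{existence} and \ref{regularity}, it remains to exclude excess $(-2)$-classes. The tangent planes of the two product solutions, together with their common limit at infinity, form a compact set modulo monodromy. Over a compact set of positive 3-planes, only finitely many $(-2)$-classes have a projection of length at most one to some plane of the set. By Lemma \ref{localform} there is therefore $\epsilon_0>0$ such that every $(-2)$-class, other than $\pm\delta$ over the tubes, has a projection of length at least $\epsilon_0$ to each of these tangent planes.

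The tangent planes of $F$ are uniformly close to those of the product solutions when $T$ is large and $\tau$ is small. A $(-2)$-class orthogonal to one of them has bounded norm, so its projection to the corresponding unperturbed plane is shorter than $\epsilon_0$. It must be $\pm\delta$, over a tube. But there (\ref{ansatz}) gives
\[
|Df|\geq|Df_0|-C(\norm\xx+|c|)\,r^{1/2}>0\qquad\text{for }r>0.
\]
So $\delta$ is orthogonal to the tangent plane only along $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quartic}]
Choose primitive vectors $\kappa_\pm$ of square $4$ in two orthogonal hyperbolic planes of $\Lambda$. Choose a real vector $e$ of square $4$, orthogonal to both, and generic enough that $e^\perp\cap\Lambda$ lies in their span. By surjectivity of the period map, there are marked K3 surfaces $S_\pm$ with periods
\[
\varpi_+=\kappa_-+ie,\qquad\varpi_-=\kappa_+-ie.
\]
Their Picard groups are $\Z\kappa_\pm$. After changing the sign of a marking if necessary, $\kappa_\pm$ embeds $S_\pm$ as a smooth quartic in $\mathbb P^3$ \cite{Huybrechts}. A generic pencil through $S_\pm$ is a Lefschetz pencil with $4\cdot3^3=108$ singular members. Blowing up its base curve and scaling $\Omega$ gives blocks satisfying (\ref{matching}). The monodromy invariants of each block form a rational subspace which contains $\kappa_\pm$ and is orthogonal to $\varpi_\pm$, as in Lemma \ref{parallel}. So they equal $\R\kappa_\pm$, and $K=0$.

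To count parameters, apply the Mayer--Vietoris sequence to the direct image of $\HH$ on $S^3$. On a disc with $108$ reflections, this sheaf has $h^0=1$, $h^2=0$ and Euler characteristic $22-108$, so $h^1=87$. By duality, its first cohomology restricts onto $\kappa_\pm^\perp$ on the boundary circle. Each solid torus therefore has $h^1=88$. The two images in the first cohomology of the neck together span $\kappa_-^\perp d\theta_+\oplus\kappa_+^\perp d\theta_-$, of dimension $42$. The cokernel in degree zero has dimension $20$. Thus $\dim H^1(S^3;\HH)=20+176-42=154$, and Theorem \ref{main} applies.
\end{proof}

\begin{rmk}
The twisted connected sum of these two blocks has $b_3=155$ \cite{K1}\cite{CHNP}. This is the dimension predicted by the adiabatic picture, in which one further parameter measures the size of the K3 fibres.
\end{rmk}

\end{document}
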